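# Learning Mallows Mixtures with Unknown Dispersions via One-Sided Fourier Deconvolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a mixture of $k$ Mallows models on $n$ items can be learned to total variation distance $\varepsilon$ in time $\mathrm{poly}(n,k,1/\varepsilon)$, provided that the dispersions are bounded away from 1. The dispersions are unknown and may differ between components. We assume no separation, no minimum weight, and no relation between $n$ and $k$. The general algorithm of Liu and Moitra for unknown dispersions takes time $n^{\mathrm{poly}(k)}$.

Our main tool computes a polynomially long list that contains the exact center of every component of noticeable weight. As in the approach of Kalavasis, Kothari, Li and Zampetakis to location mixtures, we divide by the Fourier transform of the noise. Since our noise is unknown, we divide by the transform of a slightly weaker noise. The result is inexact but has the right sign, which is enough to rule out false centers.

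The same tool list-decodes a Mallows model from an $\alpha$ fraction of inliers under noise-oblivious contamination. The list has length $\mathrm{poly}(1/\alpha)$, however many distinct centers the outliers have.

## 1 Introduction

The Mallows model [Mal57] is a standard description of noisy rankings. It has a *center* $\sigma\in S_n$ and a *dispersion* $q\in[0,1]$. The distribution $\mathrm{Mal}(\sigma,q)$ gives a ranking $X$ probability
$$P_{\sigma,q}(X)\ \propto\ q^{d(X,\sigma)},$$
where $d$ counts the pairs of items ordered differently and $0^0=1$. A population with several types is modeled by a mixture
$$\mathcal M=\sum_{j=1}^k w_j\,\mathrm{Mal}(\sigma_j,q_j).$$

Awasthi et al. [ABSV14] learned such mixtures in polynomial time for $k=2$. Liu and Moitra [LM18] did so for every constant $k$, and asked whether the dependence on $k$ can be improved. Three restrictions recur in this literature.

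1. **Few Components.** The running times in [LM18, MW22] are polynomials whose degree grows with $k$.
2. **One Known Noise Level.** The analysis in [MW22] assumes a common, known dispersion. The $n^{O(\log k)}$ algorithms of De, O'Donnell and Servedio [DOS18] also assume common, known noise. They treat conjugation-invariant noise and leave the Mallows model above open.
3. **Separation.** The faster algorithms in [CDKL15, LM18] need either distant centers or separated dispersions.

We remove all three restrictions for density estimation. Our deconvolution step has a parallel in the work of Kalavasis, Kothari, Li and Zampetakis [KKLZ26] on location mixtures in $\mathbb R^d$. They divide the characteristic function of the data by that of the noise, which exposes the mixing measure. The division is affordable when the noise has *slow Fourier decay*.

**Slow Fourier Decay for Rankings.** Fix a ranking $X$ and $s$ disjoint pairs of adjacent positions. Swapping any subset of these pairs produces a copy of $\mathbb Z_2^s$ inside $S_n$. On this cube, every Mallows model is a multiple of a translate of the kernel $g\mapsto q^{|g|}$. The normalized Fourier transform of this kernel at frequency $\chi$ is
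$$\Big(\frac{1-q}{1+q}\Big)^{|\chi|}.$$
For $s=O(\log(k/\varepsilon))$ and $q$ bounded away from 1, this is at least inverse polynomial. So on cubes of logarithmic dimension, Mallows noise has slow Fourier decay.

**Our Results.** Throughout, $q_0<1$ is a fixed constant.

**Theorem 1.1** (Informal, see Theorem 3.1). *Let $\mathcal M$ be any mixture of $k$ Mallows models on $n$ items with unknown dispersions $q_1,\dots,q_k\le q_0$. There is an algorithm that uses $\mathrm{poly}(n,k,1/\varepsilon)$ samples and time and, with probability 99%, outputs*

1. *a list that contains $\sigma_j$ for every $j$ with $w_j\ge\varepsilon/k$, and*
2. *an explicit Mallows mixture $\widehat{\mathcal M}$ with $d_{\rm TV}(\widehat{\mathcal M},\mathcal M)\le\varepsilon$.*

The theorem has two limits. The degree of the polynomial in $k/\varepsilon$ depends on $q_0$, although the degree in $n$ does not. Also, the list may contain extra rankings, and $\widehat{\mathcal M}$ may have more than $k$ components.

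**Comparison with [LM18].** Liu and Moitra recover the individual components, and they allow dispersions close to 1. They require $n\ge10k^2$, a minimum weight, and components that are statistically far from each other and from uniform. Their goal cannot be reached in time polynomial in $k$: they prove that learning the components to distance $\mu$ takes $(1/\mu)^{2k-1}$ samples. Theorem 1.1 shows that, for bounded dispersions, no exponential cost is needed to learn the distribution or to list the centers.

### 1.1 Listing the Heavy Centers

Our main tool does not require the mixture to have few components. It needs only that few components are *less noisy* than the one being sought.

**Theorem 1.2** (Informal, see Theorem 2.1). *Consider any Mallows mixture, with dispersions anywhere in $[0,1]$. Given $\tilde q\le q_0$, suppose that at most $k$ components have dispersion below $\tilde q$. In time $\mathrm{poly}(n,k,1/\alpha)$ one can compute $\mathrm{poly}(k/\alpha)$ rankings that include the center of every component with dispersion $\tilde q$ and weight at least $\alpha$.*

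### 1.2 A Further Application: Noise-Oblivious Contamination

A noise-oblivious adversary, in the terminology used by [KKLZ26], chooses the parameters of the outliers before the noise is applied. We allow such an adversary to control almost all of the data.

**Theorem 1.3** (Informal, see Theorem 4.1). *Let $q\le q_0$ be known. Suppose that each sample comes from $\mathrm{Mal}(\sigma,q)$ with probability $\alpha$, and otherwise from an arbitrary mixture of Mallows models of dispersion at least $q$. In time $\mathrm{poly}(n,1/\alpha)$ one can compute $\mathrm{poly}(1/\alpha)$ rankings that include $\sigma$.*

Against unrestricted outliers, for fixed $q>0$ and small fixed $\alpha$, the list must have length $n^{\Omega(\log(1/\alpha))}$ (Proposition 4.2).

### 1.3 Technical Overview

We build the centers one position at a time and maintain a list of candidate prefixes. Whenever the list is too long, we must find one candidate that is safe to delete. Candidates that are far apart can be distinguished from a single sample. The hard case is a large family of $m$ candidates, all differing from one prefix $z$ in $O(\log(k/\alpha))$ places.

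**Step I: Confining the dispersions.** We filter the samples so that the surviving components have dispersion within $\delta$ of $\tilde q$. A noisier component is removed because its samples agree with $z$ too rarely. A less noisy component is removed because its samples agree with *each other* too often. This last test is the only place where $k$ enters.

**Step II: One-sided deconvolution.** Each candidate $x$ determines a small cube of adjacent swaps. We deconvolve on this cube with the parameter $\tilde q-\delta$. Every surviving component then contributes a nonnegative amount to the score of $x$, so a true center has a large score.

**Step III: Few candidates score highly.** A counting inequality shows that a component either contributes little more than $\sqrt m$ to the sum of all $m$ scores, or fails one of an explicit family of linear tests. We add these tests to the filter. The average score is then small, and the lowest-scoring candidate can be deleted.

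### 1.4 Open Questions

**Open Problem #1.** Can density estimation be done in polynomial time uniformly over all dispersions in $[0,1]$? Listing the exact centers is impossible at $q=1$, so another intermediate goal would be needed.

**Open Problem #2.** Can a hypothesis with exactly $k$ components be found in polynomial time when the dispersions are unknown?

### 1.5 Related Work

**Mallows Mixtures.** Identifiability for a common dispersion follows from Zagier's determinant [Zag92]; see also [CDKL15]. Mao and Wu [MW22] obtain sample complexity logarithmic in $n$ for constant $k$. The product structure on our cubes is a special case of the block factorization in [LM18], where it is used to build tensor-product test functions.

**Fourier-Based Methods.** We share with [KKLZ26] the principle of dividing by a slowly decaying transform and its use against oblivious outliers. That paper does not consider rankings, and we do not use its sparse Fourier subroutine. Fourier inversion on $S_n$ was used for other noise models in [DOS18].

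**Population Recovery.** Extending and pruning prefixes goes back to Goldreich and Levin [GL89], and was brought to population recovery by Dvir et al. [DRWY12]. Filtering distant points before deconvolving nearby ones is an idea of Lovett and Zhang [LZ15]. De, Saks and Tang [DST16] developed it into a polynomial-time algorithm for sparse distributions on $\{0,1\}^n$ with known noise. For unknown noise in that setting, [LZ17] gives a quasi-polynomial algorithm.

## 2 An Algorithm for Listing the Heavy Centers

A ranking $\sigma$ maps positions to items. Its *cut* at $p$ is the set $\sigma[p]=\{\sigma(1),\dots,\sigma(p)\}$. A *prefix* of length $i$ is a sequence of $i$ distinct items, and its cuts are defined in the same way. For a probability measure $\nu$ on $S_n\times[0,1]$, let
$$\mathcal M_\nu=\int\mathrm{Mal}(\sigma,q)\,d\nu(\sigma,q).$$
We assume $n\ge2$ and, without loss of generality, $q_0\ge1/2$. All constants depend only on $q_0$, and $C$ may change from line to line. Real arithmetic has unit cost.

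**Theorem 2.1** (Listing Heavy Centers). *There is an algorithm that takes $k\ge1$, $\alpha,\beta\in(0,1/2]$, $\tilde q\in[0,q_0]$ and samples from $\mathcal M_\nu$. It runs in time $(k/\alpha)^Cn^{O(1)}\log(1/\beta)$ and outputs at most $(k/\alpha)^C$ rankings.*

*Let $I=[\tilde q,\min(\tilde q+1/n,\,q_0)]$, and call $\sigma$ heavy if $\nu(\{\sigma\}\times I)\ge\alpha$. If the restriction of $\nu$ to $\{q<\tilde q\}$ is supported on at most $k$ points, then with probability at least $1-\beta$ the output contains every heavy ranking.*

We collect the necessary lemmas first and prove the theorem in Section 2.4.

### 2.1 Cuts of a Mallows Ranking

A sample from $\mathrm{Mal}(\sigma,q)$ can be written as $X=\sigma\pi$ with $\pi\sim\mathrm{Mal}(\mathrm{id},q)$. For a $p$-element set $Q\subseteq[n]$, put $\mathrm{exc}(Q)=\sum_{a\in Q}a-\binom{p+1}2$.

**Fact 2.2** ([FV86]; [BB05, Section 2.4]). *Let $X=\sigma\pi\sim\mathrm{Mal}(\sigma,q)$.*

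1. *Let $\xi_1,\dots,\xi_n$ be independent, with $\Pr[\xi_t=j]\propto q^j$ on $\{0,\dots,n-t\}$. Then $X$ can be generated by letting $X(t)$ be the $(\xi_t+1)$-st unused item in the order $\sigma$.*
2. *For $D\subseteq[n-1]$ and a ranking $z$,*
$$\Pr\big[X[p]=z[p]\text{ for all }p\in D\big]=q^{j}/N_D(q).$$
*Here $N_D$ is a Gaussian multinomial coefficient, a polynomial with nonnegative coefficients that depends only on $n$ and $D$. The integer $j\ge0$ vanishes exactly when $\sigma[p]=z[p]$ for all $p\in D$.*
3. *For one cut, $\Pr[\pi[p]=Q]=q^{\mathrm{exc}(Q)}/N_p(q)$, where*
$$N_p(q)=\sum_{|Q|=p}q^{\mathrm{exc}(Q)}=\prod_{j=1}^p\frac{1-q^{n-p+j}}{1-q^j}.$$

Set
$$\bar q=\frac{1+q_0}2,\qquad \Pi=\prod_{j\ge1}(1-\bar q^{\,j})^{-1},\qquad \kappa=\frac{1-\bar q}{\Pi}.$$
Let $\mu^p_{\sigma,q}$ be the law of $X[p]$. We use two quantities that do not depend on $\sigma$:
$$a_p(q)=\mu^p_{\sigma,q}(\sigma[p])=\frac1{N_p(q)},\qquad \psi_p(q)=\|\mu^p_{\sigma,q}\|_2^2=\frac{N_p(q^2)}{N_p(q)^2}.$$

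**Lemma 2.3** (Cut Estimates). *There are constants $c_1,C_1>0$ such that, for $q\le\bar q$ and $1\le p<n$:*

* *(a) $a_p(q)\ge\kappa$, and every set other than $\sigma[p]$ has $\mu^p_{\sigma,q}$-probability at most $a_p(q)-\kappa$.*
* *(b) $-C_1\le a_p'(q)\le-c_1$, $\ \psi_p'(q)\le-c_1$, and $\|\partial_q\mu^p_{\sigma,q}\|_1\le C_1$.*
* *(c) $\Pr[\mathrm{exc}(\pi[p])\ge\ell]\le C_1e^{-c_1\ell}$ for all $\ell\ge0$.*
* *(d) $\Pr[X(t)=\sigma(t)\text{ for all }t\in J]\ge\kappa^{|J|}$ for every $J\subseteq[n]$.*

A *cut statistic* is a function $\Lambda(X)=\sum_{p<n}f_p(X[p])$. We write $\|\Lambda\|^2=\sum_p\|f_p\|_\infty^2$.

**Lemma 2.4** (Concentration). *There is a constant $K\ge1$ such that, for $q\le\bar q$, $X\sim\mathrm{Mal}(\sigma,q)$ and every cut statistic $\Lambda$,*
$$\mathbb E\,e^{\Lambda-\mathbb E\Lambda}\le e^{K^2\|\Lambda\|^2/4}.$$
*Consequently, if $\|\Lambda\|\le b$ and $b,R>0$, each of the events $\pm(\Lambda-\mathbb E\Lambda)\ge Kb\sqrt R$ has probability at most $e^{-R}$.*

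The proofs are in Appendices A and B.

### 2.2 A Counting Inequality

Write $y^S=\prod_{p\in S}y_p$. If $\|y\|_2\le b$, the conclusion of the next lemma follows from Cauchy–Schwarz. The lemma shows that a few linear inequalities can replace this norm bound.

**Lemma 2.5.** *Let $\mathcal F$ be a family of $s$-element subsets of $[i]$. One can compute, in time $\mathrm{poly}(i,2^s|\mathcal F|)$, a set $V$ of at most $2^s|\mathcal F|$ nonnegative unit vectors with the following property. If $y\in\mathbb R^i_{\ge0}$ and $\langle v,y\rangle\le b$ for all $v\in V$, then*
$$\sum_{S\in\mathcal F}y^S\le\sqrt{|\mathcal F|}\;\frac{b^s}{\sqrt{s!}}.$$

*Proof.* Let $\deg(U)$ be the number of members of $\mathcal F$ that contain $U$. For each $U$ with $\deg(U)>0$ and $t=s-|U|\ge1$, put in $V$ the vector
$$v^U_p=\sqrt{\frac{\deg(U\cup\{p\})}{t\deg(U)}}\quad(p\notin U),\qquad v^U_p=0\quad(p\in U).$$
It has unit length because $\sum_{p\notin U}\deg(U\cup\{p\})=t\deg(U)$.

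Let $\Phi(U)=\sum_{S\in\mathcal F,\,S\supseteq U}y^{S\setminus U}$. We show by induction on $t=s-|U|$ that $\Phi(U)\le b^t\sqrt{\deg(U)/t!}$. This is clear if $t=0$ or $\deg(U)=0$. Otherwise,
$$t\,\Phi(U)=\sum_{p\notin U}y_p\,\Phi(U\cup\{p\})\le\frac{b^{t-1}}{\sqrt{(t-1)!}}\sqrt{t\deg(U)}\,\langle v^U,y\rangle,$$
and the claim follows from $\langle v^U,y\rangle\le b$. Take $U=\varnothing$. ∎

### 2.3 Scoring Nearby Candidates

We work under the hypothesis of Theorem 2.1. Call a prefix *good* if a heavy ranking extends it.

**Definition 1** (Scoring Rule). A *scoring rule with margin $\theta$* for a set $\mathcal X$ of prefixes is a family of random variables $h_x\in[-1,1]$, $x\in\mathcal X$, computed from fresh samples, such that

* (i) $\mathbb E h_x\ge\theta$ for every good $x\in\mathcal X$, and
* (ii) $\sum_{x\in\mathcal X}\mathbb E h_x\le\theta|\mathcal X|/2$.

Suppose that every $\mathbb E h_x$ is estimated to within $\theta/5$. The prefix with the smallest estimate has mean at most $\theta/2+2\theta/5<\theta$, so it is not good.

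The *cut distance* between two prefixes of equal length is the number of cuts at which they differ. Put
$$r=\lceil K^2\kappa^{-2}\ln(10k/\alpha)\rceil.$$

**Lemma 2.6** (Main Lemma). *There is a constant $A$ for which the following holds with $m=\lceil e^{Ar}\rceil$. Let $z$ be a prefix of length $i<n$. Let $\mathcal X$ consist of $m$ prefixes of length $i$, each with $x[i]=z[i]$ and within cut distance $r$ of $z$. Then $\mathcal X$ has a scoring rule with margin $\theta=\alpha\kappa^{3r}/4$. It can be evaluated from $m+1$ samples in time $\mathrm{poly}(n,m)$.*

*Proof.* Put $R=2Ar$. We choose $A\ge1$ last, and no other constant depends on it. Since $k/\alpha\le e^r$, we have
$$k/\theta\le C^r.\tag{1}$$
For a prefix or ranking $\sigma$, let $T(\sigma)=\{p\le i:\sigma[p]\ne z[p]\}$.

**Blocks.** Fix $x\in\mathcal X$, and split $T(x)$ into maximal runs $\{a,\dots,b-1\}$ of consecutive integers. For such a run, $x[a-1]=z[a-1]$ and $x[b]=z[b]$. Hence $x$ nontrivially rearranges the items that $z$ places in the *block* of positions $[a,b]$. The blocks are disjoint, their union $J(x)$ has size at most $2r$, and $x$ agrees with $z$ outside $J(x)$.

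In each block choose adjacent positions $t,t+1$ such that $z$ ranks $x(t+1)$ before $x(t)$. Let $p(t)$ be the position of $x(t+1)$ in $z$. Both $t$ and $p(t)$ lie in the run. The set $z[p(t)]$ contains $x(t+1)$ but not $x(t)$. Therefore, for every ranking $\sigma$,
$$\sigma\text{ ranks }x(t)\text{ before }x(t+1)\quad\Longrightarrow\quad p(t)\in T(\sigma).\tag{2}$$
Let $G(x)$ be the set of chosen positions $t$, and let $S(x)=\{p(t):t\in G(x)\}$.

Let $E_x$ be the set of rankings that agree with $x$ at every position in $J(x)$. We record two properties:

* The sets $E_x$ are disjoint for distinct $x$ with the same $T(x)$.
* If $\sigma$ extends $x$ and $q\in I$, then $P_{\sigma,q}(E_x)\ge\kappa^{2r}$, by Lemma 2.3(d).

**A baseline distribution.** Extend $z$ arbitrarily to a ranking $\bar z$, and write $\mathbb E_0$ for expectation under $\mathrm{Mal}(\bar z,\tilde q)$. A *test* is a cut statistic $\Lambda$ with $\|\Lambda\|\le1$ that uses only cuts $p\le i$. We claim that, if $\sigma$ extends some $x\in\mathcal X$ and $q\in I$, then every test satisfies
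$$|\mathbb E_{\sigma,q}\Lambda-\mathbb E_0\Lambda|\le C_2\sqrt r.\tag{3}$$

Couple $X=\sigma\pi$ with $X'=\bar z\pi$, where $\pi\sim\mathrm{Mal}(\mathrm{id},q)$. The permutation $\bar z^{-1}\sigma$ preserves each block of $x$ and the interval $[i+1,n]$, and fixes all other positions. So $X[p]=X'[p]$ unless $\pi[p]$ contains some but not all of one such interval $[a,b]$.

For $p<a$ this forces $\mathrm{exc}(\pi[p])\ge a-p$. For $p\ge b$ it forces $\mathrm{exc}(\pi[p])\ge p+1-b$. The remaining cuts $p\le i$ belong to $T(x)$. There are at most $r+1$ intervals, so Lemma 2.3(c) gives
$$\sum_{p\le i}\Pr\big[X[p]\ne X'[p]\big]\le Cr.$$
By Cauchy–Schwarz, $|\mathbb E\Lambda(X)-\mathbb E\Lambda(X')|\le2\sqrt{Cr}$. Replacing $q$ by $\tilde q$ changes the mean by at most $C_1\sqrt i/n\le C_1$, by Lemma 2.3(b). This proves (3).

Define
$$L=K+C_2,\qquad L'=L+1+K,\qquad B=\frac{2(L'+K)}{c_1},\qquad \delta=B\sqrt{R/i}.$$

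**Short prefixes.** Suppose that $\delta>\bar q-q_0$, so that $i\le CAr$. Take $h_x=\mathbf 1[X\in E_x]$ for one sample $X$. Then (i) holds because $\alpha\kappa^{2r}\ge\theta$. By disjointness, $\sum_xh_x$ is at most the number of subsets of $[i]$ of size at most $r$, which is at most $(CA)^r$. By (1), this is at most $\theta m/2$ for large $A$.

From now on we assume $\delta\le\bar q-q_0$. In particular, $\tilde q+\delta\le\bar q$.

**The filter.** Draw $m$ *reference samples* $Y$ from $\mathcal M_\nu$. For each $0\le s\le r$, apply Lemma 2.5 to the family of distinct sets $S(x)$ of size $s$. Let $V$ be the union of the resulting sets of vectors. We use the tests
$$\begin{aligned}
\Lambda_0(X)&=-i^{-1/2}\,\#\{p\le i:X[p]=z[p]\},\\
\Lambda_Y(X)&=i^{-1/2}\,\#\{p\le i:X[p]=Y[p]\}&&\text{for each reference }Y,\\
\Lambda_v(X)&=-\textstyle\sum_{p\le i}v_p\,\mathbf 1[X[p]=z[p]]&&\text{for each }v\in V.
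\end{aligned}$$
There are at most $2^{r+1}m$ of them, and Fact 2.2(3) gives their baseline means explicitly.

Let $u(X)$ be the indicator that $\Lambda(X)\le\mathbb E_0\Lambda+L\sqrt R$ for all of these tests. Define $u^+$ in the same way with $L+1$ in place of $L$.

Suppose that $\sigma$ extends some $x\in\mathcal X$ and $q\in I$. For any choice of references, (3) and Lemma 2.4 give, for large $A$,
$$P_{\sigma,q}(u=0)\le2^{r+1}me^{-R}\le\kappa^{2r}/2.\tag{4}$$

**Components removed by the filter.** Given the references, call $(\sigma,q)$ *rejected* if $P_{\sigma,q}(u^+=1)\le e^{-R}$. By Lemma 2.4, a pair with $q\le\bar q$ is rejected whenever one of our tests satisfies
$$\mathbb E_{\sigma,q}\Lambda-\mathbb E_0\Lambda\ge L'\sqrt R.\tag{5}$$

*High dispersion: $q>\tilde q+\delta$.* Let $W=\#\{p\le i:X[p]=z[p]\}$. For $\lambda\ge0$, Fact 2.2(2) gives
$$\mathbb E_{\sigma,q}\,e^{\lambda W}\le\sum_{D\subseteq[i]}\frac{(e^\lambda-1)^{|D|}}{N_D(q)}\le\sum_{D\subseteq[i]}\frac{(e^\lambda-1)^{|D|}}{N_D(\tilde q+\delta)}=\mathbb E_{\bar z,\tilde q+\delta}\,e^{\lambda W}.$$
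Apply Lemma 2.4 to the right side and use Chernoff's bound. This yields
$$P_{\sigma,q}\Big(W\ge\sum_{p\le i}a_p(\tilde q+\delta)+K\sqrt{Ri}\Big)\le e^{-R}.$$
On the other hand, $u^+=1$ requires $W\ge\sum_{p\le i}a_p(\tilde q)-(L+1)\sqrt{Ri}$. The two sums differ by at least $c_1\delta i=c_1B\sqrt{Ri}\ge L'\sqrt{Ri}$. So every high pair is rejected.

*Low dispersion: $q<\tilde q-\delta$.* For a ranking $Y$, let
$$\Gamma(Y)=\mathbb E_{\sigma,q}\Lambda_Y-\mathbb E_0\Lambda_Y=i^{-1/2}\sum_{p\le i}\big(\mu^p_{\sigma,q}-\mu^p_{\bar z,\tilde q}\big)(Y[p]).$$
This is a cut statistic in $Y$ of norm at most 1. Suppose that $Y\sim\mathrm{Mal}(\sigma,q)$. The inequality $\langle\mu,\mu-\mu'\rangle\ge(\|\mu\|_2^2-\|\mu'\|_2^2)/2$ gives
$$\mathbb E\,\Gamma(Y)\ge\frac1{2\sqrt i}\sum_{p\le i}\big(\psi_p(q)-\psi_p(\tilde q)\big)\ge\frac{c_1\delta\sqrt i}2=(L'+K)\sqrt R.$$
So $\Lambda_Y$ satisfies (5) with probability at least $1-e^{-R}\ge1/2$.

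A low atom of $\nu$ with weight $w$ therefore escapes rejection with probability at most $e^{-wm/2}$. There are at most $k$ low atoms, and $we^{-wm/2}\le1/m$. Hence
$$\mathbb E\big[\nu(\text{low pairs that are not rejected})\big]\le k/m.\tag{6}$$

*Middle dispersion: $|q-\tilde q|\le\delta$.* For $v\in V$, Lemma 2.3(a,b) gives
$$\mathbb E_{\sigma,q}\Lambda_v-\mathbb E_0\Lambda_v\ge\kappa\,\langle v,\mathbf 1_{T(\sigma)}\rangle-C_1\delta\sqrt i.$$
Recall that $\delta\sqrt i=B\sqrt R$. If $(\sigma,q)$ is not rejected, then (5) fails for every $\Lambda_v$. In that case the vector $y=\mathbf 1_{T(\sigma)}+2\delta\mathbf 1\in\mathbb R^i$ satisfies
$$\langle v,y\rangle\le\big(\kappa^{-1}(L'+C_1B)+2B\big)\sqrt R=:C_3\sqrt R\qquad\text{for all }v\in V.\tag{7}$$

**One-sided deconvolution.** Put $\rho=\max(\tilde q-\delta,0)$. For $g\subseteq G(x)$, let $X^g$ be obtained from $X$ by swapping positions $t,t+1$ for each $t\in g$. For one more independent sample $X$, define
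$$h_x=\sum_{g\subseteq G(x)}(-\rho)^{|g|}\,u(X^g)\,\mathbf 1[X^g\in E_x].$$
At most one summand is nonzero, so $|h_x|\le1$. Up to a scalar, the Fourier transform of $g\mapsto(-\rho)^{|g|}$ is the reciprocal of that of $g\mapsto\rho^{|g|}$. This is the division step.

Fix the references and a pair $(\sigma,q)$, and write $F_x(\sigma,q)=\mathbb E_{\sigma,q}h_x$. Let $g^*$ be the set of $t\in G(x)$ for which $\sigma$ ranks $x(t+1)$ before $x(t)$. An adjacent swap changes the order of exactly one pair of items. So for $X\in E_x$,
$$P_{\sigma,q}(X^g)=q^{|g\triangle g^*|}\,P_{\sigma,q}(X^{g^*}).$$
Substitute $X\mapsto X^g$ in each summand of $F_x$. The sum over $g$ then factors, and we obtain
$$F_x(\sigma,q)=(q-\rho)^{|g^*|}\,(1-\rho q)^{|G(x)\setminus g^*|}\;P_{\sigma,q}\big(X^{g^*}\in E_x,\ u(X^{g^*})=1\big).\tag{8}$$

In particular, $F_x\ge0$ unless $(\sigma,q)$ is low.

Swapping positions $t,t+1$ changes only the cut at $t$. So at most $r$ disjoint swaps change each of our tests by at most $\sqrt r\le\sqrt R$. Thus $u(X^{g^*})\le u^+(X)$, and $|F_x|\le e^{-R}$ for every rejected pair.

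**Proof of (i).** Let a heavy $\sigma$ extend $x$, and let $q\in I$. Then $g^*=\varnothing$ and $1-\rho q\ge\kappa$. By (4) and (8), $F_x(\sigma,q)\ge\kappa^{3r}/2$. Only low pairs can contribute negatively, so (6) gives
$$\mathbb E h_x\ge\alpha\kappa^{3r}/2-e^{-R}-k/m.$$
By (1), this is at least $\theta$ for large $A$.

**Proof of (ii).** Consider a middle pair that is not rejected, with $y$ as in (7). For $t\in g^*$ we have $0\le q-\rho\le2\delta\le y_{p(t)}$. For $t\in G(x)\setminus g^*$, (2) gives $1-\rho q\le1\le y_{p(t)}$. Hence
$$F_x(\sigma,q)\le y^{S(x)}\,P_{\sigma,q}(X^{g^*}\in E_x).$$

Group the candidates by the triple $(S(x),T(x),g^*)$. Within a group the events on the right are disjoint, so the group contributes at most $y^{S(x)}$.

Given $S(x)$ of size $s$, the set $T(x)$ is determined by how far each run extends to the left and right of its element of $S(x)$. These are $2s$ nonnegative integers with sum at most $r-s$, so there are at most $\binom{r+s}{2s}\le4^r$ choices. There are at most $2^r$ choices of $g^*\subseteq T(x)$. By (7) and Lemma 2.5,
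$$\sum_{x\in\mathcal X}F_x(\sigma,q)\le8^r\sum_{s=0}^r\sqrt m\,\Big(\frac{(2C_3^2Ar)^s}{s!}\Big)^{1/2}\le\sqrt m\,(CA)^{r/2}.$$
The last step uses $r^s/s!\le e^r$.

A rejected pair contributes at most $me^{-R}$ to this sum. Every remaining pair is low and contributes at most $m$. Integrating over $\nu$ and the references, and using (6), gives
$$\sum_{x\in\mathcal X}\mathbb E h_x\le\sqrt m\,(CA)^{r/2}+me^{-R}+k.$$
By (1) and $m\ge e^{Ar}$, this is at most $\theta m/2$ once $A$ is a sufficiently large constant. ∎

### 2.4 Assembling the Algorithm

Let $M_1=\lceil2/(\alpha\kappa)\rceil$, $M_2=\lceil4/\alpha\rceil$ and $M=M_1M_2m$. Then $M\le(k/\alpha)^C$.

**Algorithm 1** (Listing heavy centers)

1. Start with the list that contains only the empty prefix.
2. For $i=1,\dots,n-1$:
   * Replace every prefix by all of its extensions by one item.
   * While the list has at least $M$ members, find a subset with a scoring rule, as described below. Estimate the mean scores from fresh samples, and delete the member with the smallest estimate.
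3. Append the missing item to each prefix and return the list.

*Proof of Theorem 2.1.* Consider at least $M$ prefixes of length $i$. We find a scoring rule in each of three cases.

*Case 1: some $M_1$ prefixes have distinct sets $x[i]$.* Use $h_x=\mathbf 1[X[i]=x[i]]$. These scores sum to at most 1, and Lemma 2.3(a) gives margin $\alpha\kappa$.

Otherwise, at least $M_2m$ prefixes share the set $x[i]$. Among them, greedily choose a maximal subset whose pairwise cut distances exceed $r$.

*Case 2: this subset has at least $M_2$ members.* Keep exactly $M_2$ of them. Let $h_x$ indicate that $X$ shares strictly more cuts with $x$ than with any other member. Again the scores sum to at most 1.

Suppose that $\sigma$ extends $x$ and $q\in I$. Let another member $x'$ differ from $x$ at the set of cuts $D$. The statistic
$$\sum_{p\in D}\big(\mathbf 1[X[p]=x[p]]-\mathbf 1[X[p]=x'[p]]\big)$$
has mean at least $\kappa|D|$ and norm $\sqrt{|D|}$. By Lemma 2.4, it is nonpositive with probability at most $e^{-\kappa^2|D|/K^2}\le\alpha/10$. Since $M_2\le5/\alpha$, a union bound gives $\mathbb E_{\sigma,q}h_x\ge1/2$. So this is a scoring rule with margin $\alpha/2$.

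*Case 3: the subset has fewer than $M_2$ members.* By maximality, one member $z$ has at least $m$ of these prefixes within cut distance $r$. Lemma 2.6 applies.

Every margin is at least $(\alpha/k)^C$, and there are at most $n^2M$ deletions. By Hoeffding's inequality and a union bound, $(k/\alpha)^C\log(n/\beta)$ fresh samples per deletion make all estimates accurate to one fifth of the margin, except with probability $\beta$. On this event no good prefix is ever deleted. ∎

## 3 Application I: Learning Mallows Mixtures

**Theorem 3.1.** *Let $\mathcal M=\sum_{j\le k}w_j\mathrm{Mal}(\sigma_j,q_j)$ with all $q_j\le q_0$. There is an algorithm that, given $k$, $\varepsilon,\beta\in(0,1/2]$ and samples from $\mathcal M$, runs in time $(k/\varepsilon)^Cn^{O(1)}\log(1/\beta)$. With probability at least $1-\beta$, it outputs a list that contains every $\sigma_j$ with $w_j\ge\varepsilon/k$, together with a Mallows mixture $\widehat{\mathcal M}$ such that $d_{\rm TV}(\widehat{\mathcal M},\mathcal M)\le\varepsilon$.*

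We need a standard way to fit mixing weights, proved in Appendix C.

**Lemma 3.2** (Fitting a Dictionary). *Let $\eta\in(0,1)$. Let $f_1,\dots,f_H$ be probability mass functions on a finite set whose sum is positive everywhere. Suppose that $\mathcal M$ is within total variation distance $2\eta$ of their convex hull. Using $\mathrm{poly}(H,1/\eta)\log(1/\beta)$ samples, evaluations and arithmetic operations, one can find a convex combination within distance $6\sqrt\eta$ of $\mathcal M$, with probability at least $1-\beta$.*

*Proof of Theorem 3.1.* Put $\eta=\varepsilon^2/36$ and $\alpha=\eta/k$. Run Algorithm 1 for each multiple $\tilde q$ of $1/n$ in $[0,q_0]$, with failure probability $\beta/(2n)$. The hypothesis of Theorem 2.1 holds in every run. So, except with probability $\beta/2$, the union $\mathcal L$ of the lists contains every $\sigma_j$ with $w_j\ge\alpha$. The other components have total weight at most $\eta$.

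For $q\le q_0$, the law of each $\xi_t$ in Fact 2.2 has a derivative in $q$ of $\ell_1$ norm at most $2\sum_jjq^{j-1}\le2(1-q_0)^{-2}$. Hence
$$d_{\rm TV}\big(\mathrm{Mal}(\sigma,q),\mathrm{Mal}(\sigma,q')\big)\le\frac{n\,|q-q'|}{(1-q_0)^2}\qquad(q,q'\le q_0).$$
Take as dictionary all $\mathrm{Mal}(\sigma,q)$ with $\sigma\in\mathcal L$ and $q\le q_0$ a multiple of $\eta(1-q_0)^2/n$. Its convex hull is within $2\eta$ of $\mathcal M$, and it includes distributions of full support. Apply Lemma 3.2 with failure probability $\beta/2$. ∎

## 4 Application II: List Decoding against Noise-Oblivious Adversaries

**Theorem 4.1.** *Let $q\le q_0$ and $\alpha,\beta\in(0,1/2]$. Let $\nu'$ be any probability measure on $S_n\times[q,1]$. Given $q$, $\alpha$ and samples from*
$$\alpha\,\mathrm{Mal}(\sigma,q)+(1-\alpha)\,\mathcal M_{\nu'},$$
*one can compute at most $\alpha^{-C}$ rankings that include $\sigma$ with probability at least $1-\beta$. The running time is $\alpha^{-C}n^{O(1)}\log(1/\beta)$. If $q$ is unknown, the same holds with a list of length $n\alpha^{-C}$.*

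*Proof.* Apply Theorem 2.1 with $k=1$ and $\tilde q=q$. The mixing measure has no mass below $\tilde q$. If $q$ is unknown, try every multiple of $1/n$ in $[0,q_0]$. The run with $\tilde q=\lfloor nq\rfloor/n$ satisfies the hypothesis. ∎

Some restriction on the outliers is necessary.

**Proposition 4.2.** *Let $0<q<1$ and $\ell=\lfloor\ln(1/\alpha)/\ln(1/q)\rfloor$. Suppose that an algorithm lists $\sigma$ with probability at least $1/2$ whenever its input distribution is $\alpha\,\mathrm{Mal}(\sigma,q)+(1-\alpha)\mathcal N$ for an arbitrary distribution $\mathcal N$. Then on some such input its expected list length is at least $\frac12\binom{\lfloor n/2\rfloor}{\ell}$.*

*Proof.* Fix $z$, and obtain $\sigma$ by swapping any $\ell$ of the position pairs $(2t-1,2t)$. The triangle inequality for $d$ gives $P_{z,q}\ge q^\ell P_{\sigma,q}\ge\alpha P_{\sigma,q}$ pointwise. So the single distribution $\mathrm{Mal}(z,q)$ is a valid input for all these $\sigma$, and each must be listed with probability at least $1/2$. ∎

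Every $\mathcal N$ is a mixture of Mallows models of dispersion 0. Thus the bound on the number of less noisy components cannot be dropped from Theorem 2.1.

## A Cut Estimates: Proof of Lemma 2.3

Write $N=N_p$. Its coefficients are nonnegative, and its constant and linear coefficients equal 1. The product formula gives $N(\bar q)\le\Pi$, and also $N(\hat q)\le C$ for $\hat q=(1+\bar q)/2$. By convexity, $1\le N'(q)\le N(\hat q)/(\hat q-\bar q)\le C$ on $[0,\bar q]$.

(a) We have $a_p(q)\ge1/\Pi\ge\kappa$. Every other set has probability at most $q\,a_p(q)\le a_p(q)-\kappa$.

(b) The first and third claims follow from $a_p'=-N'/N^2$ and $\|\partial_q\mu^p_{\sigma,q}\|_1\le2N'/N$.

For the second, let $\gamma(q)=qN'(q)/N(q)$, the mean of $\mathrm{exc}(\pi[p])$. Then $q\gamma'(q)$ is its variance. This variance is at least $\Pr[\mathrm{exc}=0]\Pr[\mathrm{exc}=1]=q/N(q)^2$, so $\gamma'\ge\Pi^{-2}$. For $q>0$,
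$$(\ln\psi_p)'(q)=-\frac2q\big(\gamma(q)-\gamma(q^2)\big)\le-\frac{2(1-\bar q)}{\Pi^2}.$$
Since $\psi_p\ge\Pi^{-2}$, the claim follows. It extends to $q=0$ by continuity.

(c) The probability is at most $\sum_{\mathrm{exc}(Q)\ge\ell}\bar q^{\,\mathrm{exc}(Q)}\le(\bar q/\hat q)^\ell N(\hat q)$.

(d) The event that $X[t-1]=\sigma[t-1]$ and $\xi_t=0$ implies $X(t)=\sigma(t)$. It has probability at least $(1-q)/\Pi\ge\kappa$. In terms of the code, it says that $\xi_t\le0$ and $\xi_j\le t-1-j$ for all $j<t$.

Intersecting these events over $t\in J$ imposes on each $\xi_j$ the smallest of several upper bounds. The probability of meeting the smallest bound is at least the product of the probabilities of meeting each one. Independence of the $\xi_j$ gives the claim. ∎

## B Concentration of Cut Statistics: Proof of Lemma 2.4

The argument follows the approach of Dedecker and Gouëzel [DG15] for Markov chains.

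**Resampling one step.** Replace $\xi_t$ by an independent copy $\xi_t'$, and let $X'$ be the resulting ranking. Put $j=\max(\xi_t,\xi'_t)$. After step $t$, the two ordered lists of unused items differ only in their first $j$ entries. Later steps remove the same indices from both lists. Once those first $j$ entries have all been removed, the sets of used items agree from then on.

Each later step with code 0 removes the first remaining entry. Let $\tau$ be the number of steps after $t$ until the $j$-th zero, where the code is padded with zeros beyond $n$. Then $X[p]=X'[p]$ unless $t\le p<t+\tau$.

The variable $\tau$ is independent of $\xi_1,\dots,\xi_{t-1}$. We have $\Pr[j\ge\ell]\le2\bar q^{\,\ell}$. Given $j$, the variable $\tau$ is stochastically dominated by a sum of $j$ independent geometric variables with success probability $1-\bar q$. So $\mathbb E\,e^{4\eta\tau}\le C$ for a sufficiently small constant $\eta>0$.

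**The martingale bound.** Put $v_p=\|f_p\|_\infty$, with $v_p=0$ for $p\ge n$. The terms with $v_p>\eta$ deviate from their means by at most $\sum_p2v_p^2/\eta$ in total. We may therefore assume that all $v_p\le\eta$. Then
$$|\Lambda(X)-\Lambda(X')|\le\Delta:=2\sum_{0\le\ell<\tau}v_{t+\ell},\qquad \Delta\le2\eta\tau,\qquad \Delta^2\le4\tau\sum_{0\le\ell<\tau}v_{t+\ell}^2.$$

The $t$-th Doob martingale difference is $D_t=\mathbb E[\Lambda(X)-\Lambda(X')\mid\xi_1,\dots,\xi_t]$. Given $\xi_{<t}$, the difference $\Lambda(X)-\Lambda(X')$ is symmetric. Jensen's inequality and $\cosh\Delta\le1+\Delta^2e^\Delta$ give
$$\mathbb E[e^{D_t}\mid\xi_{<t}]\le1+4\sum_{\ell\ge0}v_{t+\ell}^2\,\mathbb E\big[\tau e^{2\eta\tau}\mathbf 1_{\tau>\ell}\big]\le\exp\Big(C\sum_{\ell\ge0}e^{-\eta\ell}v_{t+\ell}^2\Big).$$
The last step uses $\tau\mathbf 1_{\tau>\ell}\le\eta^{-1}e^{2\eta\tau-\eta\ell}$. Multiplying over $t$ gives $\mathbb E\,e^{\Lambda-\mathbb E\Lambda}\le e^{C\|\Lambda\|^2}$.

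For the tail bounds, apply this to $\pm\frac{2\sqrt R}{Kb}\Lambda$ and use Markov's inequality. ∎

## C Fitting a Dictionary: Proof of Lemma 3.2

We combine online gradient ascent [Zin03] with a bounded substitute for the log-likelihood ratio, as in $\rho$-estimation [BB18].

Let $\Omega$ be the set of probability vectors $\lambda\in\mathbb R^H$ whose entries are all at least $\eta/H$. Write $f_\lambda=\sum_h\lambda_hf_h$. Mixing in a uniform vector with weight $\eta$ shows that some $f^*=f_{\lambda^*}$ with $\lambda^*\in\Omega$ is within $3\eta$ of $\mathcal M$.

At step $t=1,\dots,N$ we hold $\lambda_t\in\Omega$ and write $p_t=f_{\lambda_t}$. We draw $X_t\sim\mathcal M$ and take a projected gradient step for the linear reward
$$\lambda\mapsto\frac{f_\lambda(X_t)}{2p_t(X_t)}.$$
The gradients have norm at most $H^{3/2}/\eta$, and $\Omega$ has diameter at most $\sqrt2$. With the standard fixed step size, online gradient ascent has regret at most the product of these two bounds and $\sqrt N$ [Zin03].

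Put $\phi_t=(f^*-p_t)/(f^*+p_t)\in[-1,1]$. Since $\phi_t\le(f^*-p_t)/(2p_t)$ pointwise,
$$\sum_t\phi_t(X_t)\le\sqrt{2N}\,H^{3/2}/\eta.$$
By Azuma's inequality, for $N=\mathrm{poly}(H,1/\eta)\log(1/\beta)$ we have $\frac1N\sum_t\mathbb E_{\mathcal M}\phi_t\le2\eta$ with probability at least $1-\beta$.

On the other hand, $\mathbb E_{f^*}\phi_t\le\mathbb E_{\mathcal M}\phi_t+6\eta$. By Cauchy–Schwarz,
$$\mathbb E_{f^*}\phi_t=\frac12\sum_X\frac{(f^*(X)-p_t(X))^2}{f^*(X)+p_t(X)}\ge d_{\rm TV}(f^*,p_t)^2.$$
By convexity, the average $\frac1N\sum_tp_t$ is within $\sqrt{8\eta}$ of $f^*$. It is therefore within $\sqrt{8\eta}+3\eta\le6\sqrt\eta$ of $\mathcal M$. ∎
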